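\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\eps}{\varepsilon}

\title[On the domain monotonicity of Neumann eigenvalues]{On the Payne--Weinberger inequality for higher eigenvalues and the optimal constant in Neumann domain monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of how much the $k$-th Neumann eigenvalue of the Laplacian can increase when a convex domain in $\R^d$ is replaced by a larger one. Funano proved that the ratio is bounded independently of $k$, and the optimal bound was known to within a factor of four. In this paper, we show that it equals $4j_{d/2-1,1}^2/\pi^2$ in every dimension $d\geq 2$. The main step is an extension of the Payne--Weinberger inequality to all eigenvalues, with a constant which is sharp for each $k$. We also extend the Zhong--Yang inequality on closed manifolds in the same way, and give applications to Dirichlet gaps and to the extrema of eigenfunctions.
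\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^d$, $d\geq 2$, be a bounded convex domain. Its Neumann Laplacian has discrete spectrum, and we list the eigenvalues with multiplicity as
\[
0=\mu_0(\Omega)<\mu_1(\Omega)\leq\mu_2(\Omega)\leq\cdots\uparrow+\infty .
\]
Throughout, $j_d:=j_{d/2-1,1}$ is the first positive zero of the Bessel function $J_{d/2-1}$. Thus $j_d^2$ is the first Dirichlet eigenvalue of the unit ball in $\R^d$.

Dirichlet eigenvalues decrease when the domain is enlarged. By Weyl's law, so do the Neumann eigenvalues of sufficiently high index, once the two domains are fixed. One might therefore expect the same of all Neumann eigenvalues of convex domains, but this is false. The unit square has $\mu_1=\pi^2$, while a thin rectangle along its diagonal has $\mu_1$ close to $\pi^2/2$. The extent of the failure is measured by
\[
\alpha_{k,d}:=\inf\left\{\frac{\mu_k(\Omega_1)}{\mu_k(\Omega_2)}:\Omega_1\subset\Omega_2\subset\R^d\ \text{bounded convex domains}\right\},
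\]
and the problem we address is to find the best constant valid for the whole spectrum,
\begin{equation}\label{eq:problem}
\alpha_d:=\inf_{k\geq 1}\alpha_{k,d}.
\end{equation}

It is not obvious that $\alpha_d>0$. Funano first obtained a lower bound for $\alpha_{k,d}$ with a logarithmic loss in $k$ in \cite{Fun16}, and later removed this loss.

\begin{thm}[{\cite[Thm.~1.1]{Fun22}}]\label{thm:funano}
There is a universal constant $C>0$ such that $\alpha_d\geq Cd^{-2}$ for all $d\geq 2$. One may take $C=92^{-2}$.
\end{thm}

The question of the optimal constant was taken up by Freitas and Kennedy in \cite{FK}, and the associated shape optimisation problems by Cavallina et al.\ in \cite{Cav}. For the first non-zero eigenvalue one has
\begin{equation}\label{eq:PWK}
\frac{\pi^2}{\diam(\Omega)^2}\leq\mu_1(\Omega)\leq\frac{4j_d^2}{\diam(\Omega)^2}.
\end{equation}
The lower bound is the Payne--Weinberger inequality \cite{PW,Beb}, and the upper bound is due to Kr\"oger \cite{Kro99}, following Cheng \cite{Cheng}. Freitas and Kennedy showed that a thin cuboid inside a thin double cone saturates both at once.

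\begin{thm}[{\cite[Thm.~1.2]{FK}}]\label{thm:FK}
For every $d\geq 2$, $\alpha_{1,d}=\pi^2/(4j_d^2)$.
\end{thm}

As they point out, the obstacle to treating $k\geq 2$ in the same way is the lack of a sharp inequality of Payne--Weinberger type for higher eigenvalues. The best lower bound for \eqref{eq:problem} that we know of is due to Filonov and is reported in \cite[\S 3]{FK}. Together with Theorem \ref{thm:FK}, it gives
\begin{equation}\label{eq:gap}
\frac{\pi^2}{16j_d^2}\leq\alpha_d\leq\frac{\pi^2}{4j_d^2}.
\end{equation}
Our main result closes this gap.

\begin{thm}\label{thm:main}
For all $d\geq 2$, all bounded convex domains $\Omega_1\subset\Omega_2\subset\R^d$ and all $k\geq 1$,
\[
\mu_k(\Omega_1)\geq\frac{\pi^2}{4j_d^2}\,\mu_k(\Omega_2).
\]
Hence $\alpha_d=\pi^2/(4j_d^2)$. Moreover, the largest admissible constant in Theorem \ref{thm:funano} is $C=\pi^2/j_{0,1}^2\approx 1.7066$.
\end{thm}

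Our starting point is the idea behind Farrington's bound for the Neumann counting function \cite[Prop.~2.2]{Far}, versions of which also appear in \cite{GL,Fun22}. By the Payne--Weinberger inequality, a convex cell of diameter at most $\delta$ has only one eigenvalue below $\pi^2/\delta^2$. Eigenvalues can therefore be counted by counting cells, and this gives bounds which are monotone under inclusion even though the eigenvalues are not. In the opposite direction, $k+1$ points at mutual distance at least $\delta$ give $\mu_k\leq 4j_d^2/\delta^2$. A maximal $\delta$-separated set only provides cells of diameter $2\delta$, and this accounts for the factor of four in \eqref{eq:gap}.

We keep the strategy but count something else. The following quantity is still monotone under inclusion. It lies between packing and covering, and it can be used in both directions without loss.

\begin{defi}\label{def:family}
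Let $X$ be a non-empty bounded metric space, $k\geq 1$ and $\delta\geq 0$. A \emph{$\delta$-separated $k$-family} in $X$ consists of finitely many points $x_1,\dots,x_m\in X$, not necessarily distinct, and odd continuous functions $a_1,\dots,a_m:\Sph^k\to\R$ with no common zero, such that
\[
a_i(\theta)>0>a_l(\theta)\ \text{for some }\theta\in\Sph^k\quad\Longrightarrow\quad\dist(x_i,x_l)\geq\delta .
\]
The \emph{$k$-th diameter} $D_k(X)$ is the supremum of those $\delta$ for which such a family exists.
\end{defi}

One may picture a sphere of configurations of signed charges, in which only charges of opposite sign have to stay apart. We will see that $D_1(X)=\diam(X)$, so the next theorem extends \eqref{eq:PWK} to the whole spectrum with the same constants.

\begin{thm}\label{thm:twosided}
For every bounded convex domain $\Omega\subset\R^d$ and every $k\geq 1$,
\[
\frac{\pi^2}{D_k(\Omega)^2}\leq\mu_k(\Omega)\leq\frac{4j_d^2}{D_k(\Omega)^2}.
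\]
In particular, if $\Omega$ is covered by $k$ arbitrary sets of diameter at most $\delta$, then $\mu_k(\Omega)\geq\pi^2/\delta^2$. The constant $\pi^2$ is sharp for each $k$ and each $d$.
\end{thm}

The lower bound is the main point. It rests on showing that two almost disjointly supported subsolutions of the Helmholtz equation attain their maxima at least half a wavelength apart, up to a small error.

Several ingredients come from elsewhere. Estimating eigenvalues through nets goes back to Cheng \cite{Cheng} and Gromov \cite[App.~C]{Gro}. Definition \ref{def:family} expresses the coindex of a box complex of the graph joining points at distance at least $\delta$, a notion which grew out of Lov\'asz's work on chromatic numbers \cite{Lov,MZ}. Related minimax quantities for the $\infty$-Laplacian appear in \cite{JL}. We use the two-point maximum principle in the manner of Andrews and Clutterbuck \cite{AC}, but apply it to a product of two functions rather than to the increments of one. The use of a product is suggested by the formula of Alt, Caffarelli and Friedman \cite{ACF}.

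\begin{rem}
Theorem \ref{thm:main} says that $\alpha_{k,d}\geq\alpha_{1,d}$ for all $k$. We do not determine the individual constants $\alpha_{k,d}$ for $k\geq 2$.
\end{rem}

\textbf{Plan of the paper:} Section \ref{sec:counting} bounds the number of Neumann eigenvalues below a given level, from both sides, in terms of separated families. Theorems \ref{thm:main} and \ref{thm:twosided} are deduced in Section \ref{sec:proofs}. Section \ref{sec:applications} contains further consequences of the method, and Section \ref{sec:manifolds} treats closed manifolds with a lower bound on the Ricci curvature. In Appendix \ref{sec:question}, we ask whether ordinary packings can replace separated families.

\section{Bounding the Neumann counting function by separated families}\label{sec:counting}

The only topological fact we need is the Borsuk--Ulam theorem: every odd continuous map $\Sph^k\to\R^k$ has a zero. We first record the basic properties of $D_k$.

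\begin{lemma}\label{lem:basic}
Let $X$ and $Y$ be non-empty bounded metric spaces and $k\geq 1$.
\begin{itemize}
\item[(i)] If $X$ contains $k+1$ points at mutual distance at least $\delta$, then $D_k(X)\geq\delta$.
\item[(ii)] If $X$ is covered by $k$ sets of diameter at most $\delta$, then $D_k(X)\leq\delta$.
\item[(iii)] If $\eps\geq 0$ and a map $f:X\to Y$ satisfies $\dist(f(x),f(x'))\geq\dist(x,x')-\eps$ for all $x,x'\in X$, then $D_k(X)\leq D_k(Y)+\eps$.
\end{itemize}
In particular, $D_k$ is monotone under inclusion, $D_k(X)\leq D_1(X)=\diam(X)$, and $D_k(X)>0$ if $X$ is infinite.
\end{lemma}

\begin{proof}
For (i), attach the $k+1$ coordinate functions of $\Sph^k\subset\R^{k+1}$ to the given points. For (iii), keep the functions $a_i$ and replace each $x_i$ by $f(x_i)$.

For (ii), let $X_1,\dots,X_k$ be the cover and suppose there is a $\delta'$-separated $k$-family with $\delta'>\delta$. Split $\{1,\dots,m\}$ into disjoint classes $I_1,\dots,I_k$ with $x_i\in X_s$ for $i\in I_s$. By the Borsuk--Ulam theorem, there is $\theta$ such that $\sum_{i\in I_s}a_i(\theta)=0$ for every $s$. No two terms of one sum have opposite signs, because $\diam(X_s)<\delta'$. Hence all the $a_i$ vanish at $\theta$, which is a contradiction.
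\end{proof}

In the next two lemmas, $\Omega$ is bounded, smooth and strictly convex. Its outward unit normal $\nu$ then satisfies
\begin{equation}\label{eq:strict}
(x-y)\cdot\nu(x)>0\qquad\text{for }x\in\partial\Omega,\ y\in\overline\Omega\setminus\{x\}.
\end{equation}
Given $\lambda>0$, we call $\phi\in C(\overline\Omega)$ a \emph{$\lambda$-peak at $p\in\overline\Omega$} if
\begin{itemize}
\item $0\leq\phi\leq 1$ and $\phi(p)=1$;
\item on the relatively open set $\{\phi>0\}\subset\overline\Omega$, the function $\phi$ is $C^2$ and satisfies $\Delta\phi\geq-\lambda\phi$, with $\partial_\nu\phi=0$ at points of $\partial\Omega$.
\end{itemize}

\begin{lemma}\label{lem:twopoint}
Let $\kappa,\delta>0$ and $0<\lambda<\kappa^2<\pi^2/\delta^2$. Let $\phi$ and $\psi$ be $\lambda$-peaks at $p$ and $q$ respectively. If $\phi\psi\leq\cos^2(\kappa\delta/2)$ on $\overline\Omega$, then $|p-q|\geq\delta$.
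\end{lemma}

\begin{proof}
Put $w(r)=\cos(\kappa(\delta/2-r))$ for $0\leq r\leq\delta/2$. Since $\kappa\delta<\pi$, both $w$ and $w'$ are positive on $[0,\delta/2)$. Also $w(\delta/2)=1$ and $w''=-\kappa^2w$. Consider the continuous function
\[
Z(x,y)=\frac{\phi(x)\psi(y)}{w(|x-y|/2)^2}
\]
on the compact set $\{(x,y)\in\overline\Omega\times\overline\Omega:|x-y|\leq\delta\}$. We have $Z\leq 1$ when $|x-y|=\delta$. By hypothesis, we also have $Z\leq 1$ when $x=y$.

Suppose that $|p-q|<\delta$. Then $Z(p,q)>1$, so $Z$ attains its maximum at a pair $(x,y)$ with $0<|x-y|<\delta$ and $\phi(x),\psi(y)>0$. Set
\[
r=\frac{|x-y|}{2},\qquad e=\frac{x-y}{|x-y|},\qquad b=\frac{w'(r)}{w(r)}>0.
\]
At this pair,
\[
\nabla_x\log Z=\nabla\log\phi(x)-be,\qquad\nabla_y\log Z=\nabla\log\psi(y)+be.
\]
If $x\in\partial\Omega$, then the Neumann condition and \eqref{eq:strict} give $\nu(x)\cdot\nabla_x\log Z=-b\,e\cdot\nu(x)<0$. Moving $x$ inwards would then increase $Z$. Hence $x\in\Omega$, and likewise $y\in\Omega$. Both gradients therefore vanish:
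\begin{equation}\label{eq:first}
\nabla\log\phi(x)=be,\qquad\nabla\log\psi(y)=-be.
\end{equation}
Using $\Delta\log\phi=\Delta\phi/\phi-|\nabla\log\phi|^2$ and the same identity for $\psi$, we obtain
\begin{equation}\label{eq:below}
\Delta\log\phi(x)+\Delta\log\psi(y)\geq-2\lambda-2b^2.
\end{equation}

Now complete $e_1=e$ to an orthonormal basis $e_1,\dots,e_d$. For $i\geq 2$, the distance between the points $x+te_i$ and $y+te_i$ does not depend on $t$. Maximality thus gives
\[
\partial_{e_i}^2\log\phi(x)+\partial_{e_i}^2\log\psi(y)\leq 0 .
\]
Half the distance between $x+te$ and $y-te$ is $r+t$, so maximality also gives
\[
\partial_e^2\log\phi(x)+\partial_e^2\log\psi(y)\leq 2(\log w)''(r)=-2\kappa^2-2b^2 .
\]
Adding these $d$ inequalities and comparing with \eqref{eq:below}, we find $\kappa^2\leq\lambda$. This contradiction proves the lemma.
\end{proof}

Next we construct a peak which is small outside a given superlevel set. We use a large potential rather than a Dirichlet condition, so that the peak is smooth up to the boundary.

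\begin{lemma}\label{lem:peak}
Let $v\in C^\infty(\overline\Omega)$ satisfy $\partial_\nu v=0$, and let $\eps,\lambda>0$. Suppose that $g=(v-3\eps)_+$ satisfies
\begin{equation}\label{eq:good}
\int_\Omega|\nabla g|^2<\lambda\int_\Omega g^2 .
\end{equation}
Then for every $\eta>0$ there is a $\lambda$-peak $\phi$ such that $\phi\leq\eta$ on $\{v\leq\eps\}$.
\end{lemma}

\begin{proof}
Fix a smooth $h:\R\to[0,1]$ with $h=0$ on $(-\infty,1]$ and $h=1$ on $[2,\infty)$. Define
\[
\zeta=h(v/\eps),\qquad V=1-h(v/\eps-1).
\]
Then $\partial_\nu\zeta=0$, $Vg=0$, and $V=1$ wherever $\zeta<1$.

For $t>\lambda$, let $\phi\in C^\infty(\overline\Omega)$ be the positive first eigenfunction of $-\Delta+tV$ with Neumann boundary conditions, normalised by $\max\phi=1$. The trial function $g$ shows that its eigenvalue is less than $\lambda$. Therefore
\begin{equation}\label{eq:sub}
\Delta\phi\geq(tV-\lambda)\phi\geq-\lambda\phi,
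\end{equation}
and $\phi$ is a $\lambda$-peak.

Suppose that $\phi-\zeta$ has a positive maximum over $\overline\Omega$, attained at $z$. Then $\zeta(z)<1$, so $V(z)=1$. We claim that $\Delta(\phi-\zeta)(z)\leq 0$. This is clear if $z\in\Omega$. If $z\in\partial\Omega$, the tangential derivatives of $\phi-\zeta$ vanish at $z$ by maximality, and the normal derivative vanishes by the boundary conditions. Taylor's formula then shows that the Hessian is non-positive on all inward directions. Being a quadratic form, it is non-positive on all directions, and the claim follows.

By \eqref{eq:sub}, we get $(t-\lambda)\phi(z)\leq\|\Delta\zeta\|_\infty$. Since $\zeta\geq 0$, it follows that
\[
\phi-\zeta\leq\frac{\|\Delta\zeta\|_\infty}{t-\lambda}\qquad\text{on }\overline\Omega .
\]
This inequality also holds if the maximum of $\phi-\zeta$ is not positive. As $\zeta=0$ on $\{v\leq\eps\}$, it remains to take $t$ large.
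\end{proof}

We can now prove the upper bound on the number of eigenvalues below $\pi^2/\delta^2$. It takes the place of the count of convex cells.

\begin{prop}\label{prop:lower}
Let $\Omega\subset\R^d$ be a bounded convex domain, $k\geq 1$ and $\delta>0$. If $\mu_k(\Omega)<\pi^2/\delta^2$, then $\Omega$ contains a $\delta$-separated $k$-family.
\end{prop}

\begin{proof}
Choose smooth strictly convex domains $\Omega_n$ with $\overline{\Omega_n}\subset\Omega$ and $|\Omega\setminus\Omega_n|\to 0$. Restricting the first $k+1$ eigenfunctions of $\Omega$ to $\Omega_n$ and using the min-max principle gives $\limsup_n\mu_k(\Omega_n)\leq\mu_k(\Omega)$. We may therefore assume that $\Omega$ is smooth and strictly convex, and look for a family with points in $\overline\Omega$.

Fix $\lambda$ and $\kappa>0$ with $\mu_k(\Omega)<\lambda<\kappa^2<\pi^2/\delta^2$. Identify $\Sph^k$ with the $L^2$ unit sphere in the span of the first $k+1$ real eigenfunctions. Every $u\in\Sph^k$ is smooth on $\overline\Omega$, has $\partial_\nu u=0$, and satisfies
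\[
\int_\Omega\bigl(|\nabla u_+|^2-\lambda u_+^2\bigr)+\int_\Omega\bigl(|\nabla u_-|^2-\lambda u_-^2\bigr)<0 ,
\]
where $u_\pm=\max\{\pm u,0\}$. At least one of the two integrals is negative. Moreover, $(\pm u-3\eps)_+\to u_\pm$ in $H^1(\Omega)$ as $\eps\downarrow 0$. Hence \eqref{eq:good} holds for some $\eps>0$, with $v=u$ or with $v=-u$.

By compactness of $\Sph^k$, there are finitely many pairs $(v_i,\eps_i)$, $1\leq i\leq m$, satisfying \eqref{eq:good} such that for every $u\in\Sph^k$ there is an $i$ with
\[
\|u-v_i\|_\infty<\eps_i\qquad\text{or}\qquad\|u+v_i\|_\infty<\eps_i .
\]
These two inequalities never hold together, because \eqref{eq:good} forces $\|v_i\|_\infty>3\eps_i$. Consequently the odd continuous functions
\[
a_i(u)=\bigl(\eps_i-\|u-v_i\|_\infty\bigr)_+-\bigl(\eps_i-\|u+v_i\|_\infty\bigr)_+
\]
have no common zero on $\Sph^k$.

Put $A_i=\{x\in\overline\Omega:v_i(x)>\eps_i\}$ and $\eta=\cos^2(\kappa\delta/2)>0$. By Lemma \ref{lem:peak}, there is a $\lambda$-peak $\phi_i$ at some point $x_i$ with $\phi_i\leq\eta$ outside $A_i$.

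Suppose that $a_i(u)>0>a_l(u)$. Then $u>v_i-\eps_i>0$ on $A_i$, while $u<\eps_l-v_l<0$ on $A_l$. So $A_i$ and $A_l$ are disjoint, and hence $\phi_i\phi_l\leq\eta$ everywhere. Lemma \ref{lem:twopoint} gives $|x_i-x_l|\geq\delta$. The points $x_i$ and the functions $a_i$ thus form the required family.
\end{proof}

For the converse we use the radial trial functions of Cheng and Kr\"oger. Those carrying the same sign may overlap, so we add their squares.

\begin{prop}\label{prop:upper}
Let $\Omega\subset\R^d$ be a bounded convex domain which contains a $\delta$-separated $k$-family, where $\delta>0$. Then $\mu_k(\Omega)\leq 4j_d^2/\delta^2$.
\end{prop}

\begin{proof}
Put $\Lambda=4j_d^2/\delta^2$. Let $F(|x|)$ be the positive first Dirichlet eigenfunction of the ball of radius $\delta/2$ centred at the origin, extended by zero. On $(0,\delta/2)$ we have $(s^{d-1}F')'=-\Lambda s^{d-1}F$ and $F'\leq 0$. Hence, for $0<\rho\leq\delta/2$,
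\[
\int_0^\rho\bigl(F'(s)^2-\Lambda F(s)^2\bigr)s^{d-1}\,ds=\rho^{d-1}F(\rho)F'(\rho)\leq 0 .
\]
Let $(x_i,a_i)_{i=1}^m$ be the family and set $f_i(x)=F(|x-x_i|)$. Each ray from $x_i$ meets $\Omega$ in an interval starting at $x_i$. Integrating in polar coordinates about $x_i$ therefore gives
\begin{equation}\label{eq:radial}
\int_\Omega|\nabla f_i|^2\leq\Lambda\int_\Omega f_i^2,\qquad\int_\Omega f_i^2>0 .
\end{equation}

For $\theta\in\Sph^k$, define the Lipschitz functions
\[
G_\theta^\pm=\Bigl(\sum_{i=1}^m\bigl(a_i(\theta)_\pm\bigr)^2f_i^2\Bigr)^{1/2},\qquad G_\theta=G_\theta^+-G_\theta^- .
\]
If $a_i(\theta)>0>a_l(\theta)$, the open balls of radius $\delta/2$ about $x_i$ and $x_l$ are disjoint. Thus $G_\theta^+G_\theta^-=0$, so that $G_\theta^\pm$ are the positive and negative parts of $G_\theta$. The Euclidean norm on $\R^m$ is $1$-Lipschitz, so almost everywhere
\[
G_\theta^2=\sum_ia_i(\theta)^2f_i^2,\qquad|\nabla G_\theta|^2\leq\sum_ia_i(\theta)^2|\nabla f_i|^2 .
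\]
By \eqref{eq:radial}, each $G_\theta$ is non-zero and has Rayleigh quotient at most $\Lambda$.

The map $\theta\mapsto G_\theta$ is odd and continuous into $L^2(\Omega)$. By the Borsuk--Ulam theorem, some $G_\theta$ is orthogonal to the $k$ eigenfunctions corresponding to $\mu_0,\dots,\mu_{k-1}$. Hence $\mu_k(\Omega)\leq\Lambda$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:twosided}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:twosided}]
By Lemma \ref{lem:basic}, $0<D_k(\Omega)<\infty$. If $\delta>D_k(\Omega)$, there is no $\delta$-separated $k$-family in $\Omega$, so Proposition \ref{prop:lower} gives $\mu_k(\Omega)\geq\pi^2/\delta^2$. If $0<\delta<D_k(\Omega)$, there is such a family, so Proposition \ref{prop:upper} gives $\mu_k(\Omega)\leq 4j_d^2/\delta^2$. Letting $\delta\to D_k(\Omega)$ proves both bounds. The statement about covers follows from Lemma \ref{lem:basic}(ii).

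For sharpness, take $R_\eps=(0,1)\times(0,\eps)^{d-1}$ with $\eps<1/k$, so that $\mu_k(R_\eps)=\pi^2k^2$. Cutting the long side into $k$ equal parts shows that $D_k(R_\eps)^2\leq k^{-2}+(d-1)\eps^2$. Hence $\mu_k(R_\eps)D_k(R_\eps)^2\to\pi^2$ as $\eps\downarrow 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $D_k(\Omega_1)\leq D_k(\Omega_2)$, Theorem \ref{thm:twosided} yields
\[
\mu_k(\Omega_1)\geq\frac{\pi^2}{D_k(\Omega_1)^2}\geq\frac{\pi^2}{D_k(\Omega_2)^2}\geq\frac{\pi^2}{4j_d^2}\,\mu_k(\Omega_2).
\]
So $\alpha_d\geq\pi^2/(4j_d^2)$, and equality holds by Theorem \ref{thm:FK}.

The largest admissible constant in Theorem \ref{thm:funano} is $\inf_{d\geq 2}d^2\alpha_d$. For $d=2$, we have $d^2\alpha_d=\pi^2/j_{0,1}^2$. The trial function $1-|x|^2$ on the unit ball gives $j_d^2\leq d(d+4)/2$. For $d\geq 3$, it follows that
\[
d^2\alpha_d\geq\frac{\pi^2d}{2(d+4)}\geq\frac{3\pi^2}{14}>\frac{\pi^2}{j_{0,1}^2},
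\]
because $j_{0,1}^2>5$. The infimum is therefore attained at $d=2$.
\end{proof}

\section{Geometric stability and other applications}\label{sec:applications}

As $D_k$ depends only on distances, Theorem \ref{thm:main} survives when the inclusion is only approximate. The two domains need not even have the same dimension.

\begin{thm}\label{thm:stability}
Let $\Omega_1\subset\R^n$ and $\Omega_2\subset\R^d$ be bounded convex domains, and let $\eps\geq 0$. Suppose that some map $f:\Omega_1\to\Omega_2$ satisfies $|f(x)-f(y)|\geq|x-y|-\eps$ for all $x,y\in\Omega_1$. Then, for all $k\geq 1$,
\[
\frac{\pi}{\sqrt{\mu_k(\Omega_1)}}\leq\frac{2j_d}{\sqrt{\mu_k(\Omega_2)}}+\eps .
\]
\end{thm}

\begin{proof}
Combine Lemma \ref{lem:basic}(iii) with Theorem \ref{thm:twosided}.
\end{proof}

No continuity of $f$ is needed. In particular, one may take $\eps=0$ whenever $\Omega_1$ is a $1$-Lipschitz image of $\Omega_2$, such as an orthogonal projection, by letting $f$ be any right inverse.

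The lower bound in Theorem \ref{thm:twosided} is also unaffected by a log-concave weight. For a convex function $W\in C^\infty(\Omega)$, define
\[
\mu_k(\Omega,W)=\inf_{\dim E=k+1}\ \max_{u\in E\setminus\{0\}}\frac{\int_\Omega|\nabla u|^2e^{-W}}{\int_\Omega u^2e^{-W}},
\]
where $E$ ranges over subspaces of $H^1_{\mathrm{loc}}(\Omega)$ on which both integrals are finite. We write $\lambda_1(\Omega)<\lambda_2(\Omega)\leq\cdots$ for the Dirichlet eigenvalues.

\begin{prop}
Let $\Omega\subset\R^d$ be a bounded convex domain and $k\geq 1$. Then $\mu_k(\Omega,W)\geq\pi^2/D_k(\Omega)^2$ for every convex $W\in C^\infty(\Omega)$. Consequently,
\[
\lambda_{k+1}(\Omega)-\lambda_1(\Omega)\geq\frac{\pi^2}{D_k(\Omega)^2}\geq\frac{\pi^2}{4j_d^2}\,\mu_k(\Omega).
\]
\end{prop}

\begin{proof}
In Lemmas \ref{lem:twopoint} and \ref{lem:peak} and in Proposition \ref{prop:lower}, use the measure $e^{-W}dx$ and the operator $L=\Delta-\nabla W\cdot\nabla$. After the reduction to $\Omega_n$, the weight is smooth up to the boundary. Only two steps are affected. In Lemma \ref{lem:peak}, the gradient of $\phi-\zeta$ vanishes at $z$, so $L(\phi-\zeta)(z)\leq 0$ as required. In Lemma \ref{lem:twopoint}, by \eqref{eq:first}, the right-hand side of \eqref{eq:below} gains the term $b(\nabla W(x)-\nabla W(y))\cdot e$. This is non-negative because $W$ is convex, so the contradiction remains. This proves the first assertion.

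Let $u_1,u_2,\dots$ be the Dirichlet eigenfunctions, with $u_1>0$. By a theorem of Brascamp and Lieb \cite{BL}, $W=-2\log u_1$ is convex. For $u\in H_0^1(\Omega)$, we have the ground state identity
\[
\int_\Omega|\nabla(u/u_1)|^2u_1^2=\int_\Omega\bigl(|\nabla u|^2-\lambda_1u^2\bigr).
\]
Taking $E$ to be the span of $u_i/u_1$, $1\leq i\leq k+1$, gives $\mu_k(\Omega,W)\leq\lambda_{k+1}-\lambda_1$. The last inequality in the statement is the upper bound of Theorem \ref{thm:twosided}.
\end{proof}

Finally, Lemma \ref{lem:twopoint} has a consequence for individual eigenfunctions in which the domain need not be convex.

\begin{cor}
Let $u$ be a real Dirichlet eigenfunction with eigenvalue $\lambda$ on a bounded Lipschitz domain $U\subset\R^d$. If $p$ and $q$ maximise $|u|$ over two distinct nodal domains, then $|p-q|\geq\pi/\sqrt\lambda$.
\end{cor}

\begin{proof}
The function $u$ is continuous on $\overline U$ and vanishes on $\partial U$. Let $\Omega$ be a ball containing $\overline U$. Restrict $|u|$ to each of the two nodal domains, extend by zero and normalise. This gives $\lambda$-peaks at $p$ and $q$ whose product vanishes. Lemma \ref{lem:twopoint} then applies for every $\delta<\pi/\sqrt\lambda$.
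\end{proof}

\section{Riemannian manifolds}\label{sec:manifolds}

On a manifold, one cannot in general cut the space into convex cells. The proofs in Section \ref{sec:counting} never do so, and they carry over with few changes. Let $M$ be a closed connected Riemannian manifold of dimension $d\geq 2$ with $\Ric\geq(d-1)K$, and denote its Laplace eigenvalues by $0=\mu_0(M)<\mu_1(M)\leq\cdots$.

Let $c$ solve $c''+Kc=0$ with $c(0)=1$ and $c'(0)=0$. Call $\delta>0$ \emph{admissible} if $K\delta^2<\pi^2$. For such $\delta$, let $\Lambda_-(\delta)$ be the lowest eigenvalue of
\[
-(c^{d-1}w')'=\Lambda c^{d-1}w\quad\text{on }(0,\delta/2),\qquad w(0)=w'(\delta/2)=0 .
\]
Let $\Lambda_+(\delta)$ be the first Dirichlet eigenvalue of a ball of radius $\delta/2$ in the simply connected $d$-dimensional space of constant curvature $K$. Both are continuous in $\delta$. For $K=0$, they equal $\pi^2/\delta^2$ and $4j_d^2/\delta^2$ respectively.

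\begin{thm}\label{thm:manifold}
For every $k\geq 1$ such that $D_k(M)$ is admissible,
\[
\Lambda_-(D_k(M))\leq\mu_k(M)\leq\Lambda_+(D_k(M)).
\]
\end{thm}

By the diameter theorems of Myers and Cheng, admissibility is automatic unless $M$ is a round sphere of curvature $K$. For $k=1$, the upper bound is Cheng's \cite{Cheng}. The lower bound for $k=1$ is due to Zhong and Yang \cite{ZY} when $K=0$, and to Kr\"oger \cite{Kro92} in general, see also \cite{BQ,AC}.

\begin{proof}
We begin with the upper bound. Let $0<\delta<D_k(M)$, and let $F$ be the radial profile of the first eigenfunction of the model ball of radius $\delta/2$, extended by zero. Cheng showed in the proof of \cite[Thm.~1.1]{Cheng} that, for every $p\in M$, the function $F(\dist(p,\cdot))$ has Rayleigh quotient at most $\Lambda_+(\delta)$. With this in place of \eqref{eq:radial}, the proof of Proposition \ref{prop:upper} gives $\mu_k(M)\leq\Lambda_+(\delta)$. Now let $\delta\uparrow D_k(M)$.

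For the lower bound, let $\delta$ be admissible and suppose that $\mu_k(M)<\lambda<\kappa^2<\Lambda_-(\delta)$. It suffices to find a $\delta$-separated $k$-family. Indeed, we then have $\mu_k(M)\geq\Lambda_-(\delta)$ for all admissible $\delta>D_k(M)$, and may let $\delta\downarrow D_k(M)$.

Let $w$ solve
\[
-(c^{d-1}w')'=\kappa^2c^{d-1}w,\qquad w(\delta/2)=1,\quad w'(\delta/2)=0 .
\]
If $w$ vanished at some $r_0\in[0,\delta/2)$, then $w\mathbf 1_{[r_0,\delta/2]}$ would be a trial function for $\Lambda_-(\delta)$ with quotient $\kappa^2$, which is impossible. So $w>0$ on $[0,\delta/2]$. Integrating the equation then gives $w'>0$ on $[0,\delta/2)$.

Define $\lambda$-peaks as before, without the boundary condition. Lemma \ref{lem:peak} and the construction of the functions $a_i$ in Proposition \ref{prop:lower} apply unchanged on $M$, now with $\eta=w(0)^2$. It therefore remains to prove the analogue of Lemma \ref{lem:twopoint}: if $\phi$ and $\psi$ are $\lambda$-peaks at $p$ and $q$ with $\phi\psi\leq w(0)^2$, then $\dist(p,q)\geq\delta$.

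Suppose not. As before, the function $\phi(x)\psi(y)/w(\dist(x,y)/2)^2$ attains its maximum over $\{\dist(x,y)\leq\delta\}$ at a pair with $\phi(x),\psi(y)>0$ and $2r:=\dist(x,y)\in(0,\delta)$. Put $b=w'(r)/w(r)$, and let $\gamma:[-r,r]\to M$ be a minimising unit speed geodesic from $y$ to $x$.

Let $\gamma_t$ be any smooth variation of $\gamma$, and let $\ell(t)$ be its length. The length is at least the distance between the endpoints, and $w$ is increasing. Hence
\begin{equation}\label{eq:variation}
t\longmapsto\log\phi(\gamma_t(r))+\log\psi(\gamma_t(-r))-2\log w(\ell(t)/2)
\end{equation}
has a local maximum at $t=0$. This holds whether or not $x$ lies in the cut locus of $y$. The first variation formula gives $\nabla\log\phi(x)=b\gamma'(r)$ and $\nabla\log\psi(y)=-b\gamma'(-r)$, so \eqref{eq:below} remains valid.

Let $E_1=\gamma',E_2,\dots,E_d$ be a parallel orthonormal frame along $\gamma$. We use $d$ variations. The first extends $\gamma$ by a length $t$ at each end, so that $\ell_1(t)/2=r+t$. For $i\geq 2$, we take
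\[
\gamma_t(s)=\exp_{\gamma(s)}\Bigl(t\,\frac{c(s)}{c(r)}E_i(s)\Bigr).
\]
In each case the endpoints move along unit speed geodesics. For $i\geq 2$ we have $\ell_i'(0)=0$, and the second variation formula gives
\[
\sum_{i=2}^d\ell_i''(0)=\frac1{c(r)^2}\int_{-r}^r\bigl((d-1)(c')^2-c^2\Ric(\gamma',\gamma')\bigr)\,ds\leq 2(d-1)\frac{c'(r)}{c(r)} .
\]
Here we used $(c')^2-Kc^2=(cc')'$. Adding the second derivatives of \eqref{eq:variation} over the $d$ variations, we obtain
\[
\Delta\log\phi(x)+\Delta\log\psi(y)\leq 2(\log w)''(r)+2(d-1)b\,\frac{c'(r)}{c(r)}=-2\kappa^2-2b^2 .
\]
Since $\lambda<\kappa^2$, this contradicts \eqref{eq:below}.
\end{proof}

Taking $K=0$ and using Lemma \ref{lem:basic}, we obtain the following.

\begin{cor}
Let $M$ and $N$ be closed connected manifolds of dimension at least two with non-negative Ricci curvature. Let $d=\dim M$ and $k\geq 1$.
\begin{itemize}
\item[(i)] If $M$ is covered by $k$ sets of diameter at most $\delta$, then $\mu_k(M)\geq\pi^2/\delta^2$.
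\item[(ii)] If there is a $1$-Lipschitz map from $M$ onto $N$, then $\mu_k(N)\geq\pi^2\mu_k(M)/(4j_d^2)$.
\end{itemize}
\end{cor}

Part (i) is a lower bound of Gromov's type whose constant does not depend on the dimension. In part (ii), no relation between the volume measures of $M$ and $N$ is assumed.

\appendix

\section{An open question}\label{sec:question}

Let $P_k(X)$ be the supremum of those $\delta$ for which $X$ contains $k+1$ points at mutual distance at least $\delta$. Lemma \ref{lem:basic}, together with the cover by balls about a maximal separated set, gives $P_k\leq D_k\leq 2P_k$. Since $P_k$ is the more familiar quantity, it is natural to ask whether it already suffices in Theorem \ref{thm:twosided}.

\begin{question}\label{q:packing}
Does $\mu_k(\Omega)\geq\pi^2/P_k(\Omega)^2$ hold for every bounded convex domain $\Omega\subset\R^d$ and every $k\geq 1$?
\end{question}

The inequality is true for $k=1$, and it becomes an equality for each $k$ in the limit of thin cuboids. For the unit disc and $k=2$ it holds only narrowly: $\mu_2\approx 3.39$, whereas $P_2=\sqrt3$ and $\pi^2/3\approx 3.29$.

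The corresponding statement under non-negative Ricci curvature is false. On the flat torus with side lengths $2\pi$ and $\eps<2\pi$ we have $\mu_2=1$, while $\pi^2/P_2^2\to 9/4$ as $\eps\downarrow 0$. Thus $D_k$ cannot be replaced by $P_k$ in Theorem \ref{thm:manifold}, and a positive answer to Question \ref{q:packing} would have to use a property of convex domains which flat tori do not share.

\end{document}
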